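\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\operatorname O}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Congruent Partitions of the Sphere:\\ Borel Pieces via a Reflection Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $r\geq11$ be odd. We prove that the sphere $\Sph^2$ is the disjoint
union of $r$ pairwise isometric Borel sets, and we construct these sets
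without the axiom of choice. For these values of $r$, which include every
prime $r\geq11$, this answers the isometric form of a question raised by
Mycielski in 1957. Some of the isometries used on $\Sph^2$ reverse
orientation. On every sphere of even dimension at least four, we obtain the
same conclusion with rotations alone. The proof uses a subgroup of
$\OO(3)$ that is Galois conjugate to a hyperbolic triangle group. A
majority rule defines the partition off countably many great circles, and
perfect matchings and an infinite subtree of a hyperbolic tessellation
extend it to the remaining points.
\end{abstract}

\section{Introduction}

Let $\Sph^d$ be the unit sphere in $\R^{d+1}$, and let $r\geq2$ be an
integer. An \emph{$r$-division} of $\Sph^d$ is a partition
\begin{equation}\label{eq:division}
  \Sph^d=t_0A\sqcup t_1A\sqcup\dots\sqcup t_{r-1}A,
  \qquad A\subset\Sph^d,\quad t_0,\dots,t_{r-1}\in\OO(d+1).
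\end{equation}
The partition must be exact: no point may be omitted or covered twice. We
call it a \emph{division by rotations} if every $t_j$ lies in $\SO(d+1)$,
and we call it Borel or measurable if $A$ is. We write $-1$ for the
antipodal map.

If $d$ is odd, the $r$th roots of unity act freely on
$\Sph^d\subset\C^{(d+1)/2}$, and Borel divisions by rotations are easy to
write down. If $d$ is even, every rotation has a fixed point, and the
problem belongs to the circle of ideas around the Banach--Tarski paradox.
Robinson \cite{Robinson} proved that $\Sph^2$ has an $r$-division by
rotations for each $r\geq3$. Mycielski \cite{Mycielski55} showed that one
set $A$ can serve for all $r\geq3$ at once. Both proofs select points from
uncountably many orbits.

In 1957, Mycielski \cite{Mycielski57} asked whether $\Sph^2$ can be divided
without the axiom of choice. Wagon \cite[Question~4.15]{Wagon} later asked
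for a measurable $3$-division. Conley, Marks, and Unger \cite{CMU} obtained
divisions whose pieces have the property of Baire, for every $r\geq3$.
Conley, Greb\'{\i}k, and Pikhurko \cite{CGP}, who formulate the questions
of Mycielski and Wagon for rotations and record both as open, found two
obstructions. A generic tuple of rotations admits no measurable division.
At the other extreme, when $d$ is even, rotations that generate a finite
group admit no division at all. For even $d\geq4$ and $r\geq3$, measurable
divisions by rotations are known; see \cite[Theorem~6.6]{TW} and
\cite{CGP}. They use Robinson's division on a two-dimensional subsphere,
so they too depend on the axiom of choice.

A simple example shows where the difficulty lies. Let $\rho$ be a rotation
of $\Sph^2$ of order $r\geq3$, with poles $\pm N$, and let $A$ be a
half-open lune of angle $2\pi/r$ between the poles. Then
\begin{equation}\label{eq:lunes}
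  \Sph^2\setminus\{\pm N\}=A\sqcup\rho A\sqcup\dots\sqcup\rho^{r-1}A .
\end{equation}
Only two points are missing. However, isometries that preserve
$\{\pm N\}$ cannot share these two points equally among $r$ pieces, and
every symmetry of the lune preserves $\{\pm N\}$. In this paper, we replace
the lune by a polygonal set with a symmetry that moves the poles, and we
use that symmetry to remove the defect.

\subsection{Main results}

Our first theorem concerns the two-dimensional sphere.

\begin{theorem}\label{thm:main}
Let $r\geq11$ be odd. Then $\Sph^2$ has a Borel $r$-division. The
isometries $t_j$ are explicit, and the set $A$ is defined without the axiom
of choice. Outside a countable union of great circles, $A$ coincides with a
finite union of spherical polygons.
\end{theorem}

No factorization of $r$ is used, so the theorem covers every prime number
of pieces from $11$ on. The isometries are listed in \eqref{eq:T}. Some of
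them have determinant $-1$. Theorem~\ref{thm:main} therefore answers
Mycielski's question, for these $r$, when congruent means isometric. It
does not give a division of $\Sph^2$ by rotations, and it says nothing
about even $r$ or about $r\leq9$. In particular, Wagon's case $r=3$ remains
open.

In higher dimensions, the same construction gives rotations.

\begin{theorem}\label{thm:higher}
Let $r\geq11$ be odd, and let $d\geq4$ be even. Then $\Sph^d$ has a Borel
$r$-division by rotations, defined without the axiom of choice.
\end{theorem}

\subsection{Main ideas of the proof}

Condition \eqref{eq:division} can be checked separately on each orbit of a
group $\Gamma$ containing the $t_j$. As in Robinson's work, orbits with
nontrivial stabilizers need their own treatment. We take
$\Gamma=W\times\{\pm1\}$, where $W$ is generated by three reflections of
$\R^3$. As an abstract group, $W$ is the symmetry group of a tessellation
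of the hyperbolic plane in which $r$ polygons meet at each vertex. This
turns the problem on each orbit into a problem on a planar graph $X$.

\emph{The majority rule.} Off countably many great circles, we construct a
polygonal fundamental domain for a rotation $\rho$ of order $r$
(Proposition~\ref{prop:generic}). It is invariant under a group $H$ of
order eight, which does not preserve the axis of $\rho$. Each power of
$\rho$ in \eqref{eq:lunes} can therefore be multiplied on the right by any
element of $H$ without changing the pieces. The simplest set of this kind
is a pair of antipodal rhombi in an earth map tiling. Symmetries that move
the poles are familiar from the flip modifications of such tilings; see
\cite{CLY}.

\emph{Invariant matchings.} An $H$-invariant fundamental domain for $\rho$
on an orbit is the same thing as a perfect matching of $X$ that is
invariant under the stabilizer. Tutte's theorem supplies such a matching
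for every remaining orbit except that of the poles
(Proposition~\ref{prop:nonpolar}). A single matching serves all points
that lie on exactly one of the circles, so only countably many matchings
are needed.

\emph{The poles.} On the orbit of $N$, the rotation $\rho$ has no
fundamental domain. We choose the factors from $H$ so that two further
local solutions of \eqref{eq:division} become available
(Lemma~\ref{lem:patterns}). The first covers the poles using points
elsewhere in their orbit. The second passes the resulting imbalance on to
neighboring vertices of $X$. Together they fill an infinite subtree of $X$,
whose complement again has an invariant perfect matching
(Proposition~\ref{prop:polar}).

\emph{The role of the assumptions on $r$.} Oddness is used in the majority
rule, in the Galois conjugation, and to ensure that a reflection fixing a
vertex of $X$ fixes exactly one edge there. The inequality $r\geq11$ keeps
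the branches of the subtree apart.

\section{Preliminaries}\label{sec:preliminaries}

From now on, $r\geq11$ is odd and $m=r+2$. Thus $m$ is odd, $m\geq13$, and
$\gcd(m,r)=1$.

\subsection{Tiles}

Let a group $\Gamma$ act on a set $\Omega$, and let $T\subset\Gamma$ be
finite. We call $A\subset\Omega$ a \emph{$T$-tile} of $\Omega$ if the sets
$tA$, $t\in T$, partition $\Omega$. Equivalently,
\begin{equation}\label{eq:tile}
  \sum_{t\in T}1_A(t^{-1}x)=1\qquad\text{for every }x\in\Omega .
\end{equation}
The group $\Gamma$ always acts on itself by left multiplication.

\begin{lemma}\label{lem:pullback}
Let $\phi\colon\Omega\to\Omega'$ be surjective and $\Gamma$-equivariant.
Then $A'$ is a $T$-tile of $\Omega'$ if and only if $\phi^{-1}(A')$ is a
$T$-tile of $\Omega$. In particular, a $T$-tile of $\Gamma$ that is
invariant under right multiplication by the stabilizer of a point $x$
projects to a $T$-tile of the orbit $\Gamma x$.
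\end{lemma}

\begin{proof}
The sum in \eqref{eq:tile} for $\phi^{-1}(A')$ at a point $y$ equals the
sum for $A'$ at $\phi(y)$. For the last assertion, take
$\phi(\gamma)=\gamma x$.
\end{proof}

\subsection{A reflection group and its tessellation}

Put $\alpha=\sin\frac{\pi}{2m}$ and $\beta=\sin\frac{\pi}{2r}$, and consider
the unit vectors
\[
  e_0=(1,0,0),\qquad
  e_1=\bigl(\alpha,\beta,\sqrt{1-\alpha^2-\beta^2}\bigr),\qquad
  e_2=(0,1,0).
\]
Let $s_i$ be the reflection in $e_i^\perp$, and let
$W=\langle s_0,s_1,s_2\rangle\leq\OO(3)$. The reflections $s_0$ and $s_2$
commute. Since $\alpha=\cos\frac{(m-1)\pi}{2m}$ and
$\beta=\cos\frac{(r-1)\pi}{2r}$, the products
\[
  w=s_1s_0,\qquad \rho=s_1s_2
\]
are rotations through $\frac{2\pi}{m}\cdot\frac{m-1}2$ and
$\frac{2\pi}{r}\cdot\frac{r-1}2$. Their orders are $m$ and $r$. Let $N$ be
a unit vector orthogonal to $e_1$ and $e_2$, so that $\pm N$ are the poles
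of $\rho$.

\begin{lemma}\label{lem:coxeter}
The relations $s_i^2=(s_0s_2)^2=(s_1s_0)^m=(s_1s_2)^r=1$ form a
presentation of $W$.
\end{lemma}

\begin{proof}
We have $s_ie_j=e_j-2\langle e_i,e_j\rangle e_i$. Hence, in the basis
$e_0,e_1,e_2$, the matrices of the $s_i$ have entries in the cyclotomic
field of order $mr$. Write $\zeta_n=e^{2\pi i/n}$. As $m$ and $r$ are
coprime, this field has an automorphism that sends $\zeta_m^{(m-1)/2}$ to
$\zeta_m$ and $\zeta_r^{(r-1)/2}$ to $\zeta_r$. It sends $\alpha$ to
$\pm\cos(\pi/m)$ and $\beta$ to $\pm\cos(\pi/r)$. After changing the signs
of the first and last basis vectors if necessary, the conjugate matrices
are those of the standard geometric representation of the Coxeter group
with the stated presentation. That representation is faithful
\cite[Section~5.4]{Humphreys}.
\end{proof}

Consequently, $W$ acts on the hyperbolic plane as the full symmetry group
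of the tessellation by regular $m$-gons with $r$ at each vertex. Let $X$ be
the graph of vertices and edges of this tessellation. An \emph{arc} is an
oriented edge. The dihedral group
\[
  D=\langle s_1,s_2\rangle
\]
of order $2r$ is the stabilizer of a vertex $v_0$, and $\rho$ acts as a
rotation through $2\pi/r$ about $v_0$. There is an arc $a_0$ leaving $v_0$
that is reversed by $s_0$ and has stabilizer $M=\{1,s_2\}$.

A finite subgroup of $W$ fixes a point of the hyperbolic plane, so it lies
in a dihedral group of order $4$, $2m$, or $2r$. Since $m$ and $r$ are odd,
\begin{equation}\label{eq:no2r}
  W\text{ has no element of order }2r .
\end{equation}
In particular $-1\notin W$, because $-\rho$ has order $2r$. We set
\[
  \Gamma=W\times\{\pm1\}\leq\OO(3),
\]
and we let $-1$ act trivially on $X$. The stabilizers in $\Gamma$ of $v_0$,
of $a_0$, and of the edge underlying $a_0$ are, respectively,
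\[
  K=\pm D,\qquad L=\pm M,\qquad H=L\cup s_0L .
\]
The group $H$ is abelian of order eight.

To $\gamma\in\Gamma$ we attach the vertex $v(\gamma)=\gamma^{-1}v_0$ and
the arc $a(\gamma)=\gamma^{-1}a_0$. Thus vertices correspond to the cosets
$K\gamma$, and arcs to the cosets $L\gamma$. The reverse of $a(\gamma)$ is
$a(s_0\gamma)$. The arcs leaving $v(\gamma)$ are, in cyclic order,
\begin{equation}\label{eq:cyclic}
  a(\gamma),\ a(\rho\gamma),\ \dots,\ a(\rho^{r-1}\gamma).
\end{equation}
Right multiplication by $g\in\Gamma$ corresponds to the action of $g^{-1}$
on $X$.

Call a line through the origin of $\R^3$ \emph{polar} if it has the form
$\R\gamma N$ with $\gamma\in\Gamma$.

\begin{lemma}[Stabilizers]\label{lem:stabilizers}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The stabilizer of $N$ in $\Gamma$ is $D$.
\item Let $\Lambda$ be the stabilizer in $W$ of a line that is not polar.
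Then $\Lambda$ is virtually abelian, and every vertex of $X$ has a
stabilizer of order at most two in $\Lambda$.
\item The line $\R e_2$ is not polar.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\in W$ preserves $\R N$, then $g\rho g^{-1}=\rho^{\pm1}$. The only
fixed point of $\rho$ in the hyperbolic plane is $v_0$, so $g\in D$.
Elements of $D$ fix $N$, whereas elements of $-D$ send it to $-N$. This
proves (i).

In (ii), the group $\Lambda$ embeds in $\OO(1)\times\OO(2)$, so it is
virtually abelian. A subgroup of $\gamma D\gamma^{-1}$ with more than two
elements contains a nontrivial rotation of odd order about $\R\gamma N$.
Such a rotation preserves no line other than its axis, so it does not
belong to $\Lambda$.

Finally, if $\R e_2$ were polar, then $s_2$ would commute with a conjugate
of $\rho$. Their product would contradict \eqref{eq:no2r}.
\end{proof}

\subsection{Cycles and matchings}

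A vertex of a simple cycle in $X$ is \emph{sharp} if the two edges of the
cycle at that vertex are consecutive in the cyclic order around it. The
next lemma is a form of the Euler characteristic count behind Dehn's
algorithm.

\begin{lemma}\label{lem:cycles}
If a simple cycle in $X$ has length $n$ and has $b$ vertices that are not
sharp, then
\begin{equation}\label{eq:cycles}
  n\geq m+5b .
\end{equation}
Moreover, a finite subgraph of $X$ with $k$ vertices has at most $4k/3$
edges.
\end{lemma}

\begin{proof}
Suppose that the open disc bounded by the cycle contains $n_0$ vertices,
$n_1$ open edges, and $n_2$ open faces. Then $n_0-n_1+n_2=1$ and
$mn_2=2n_1+n$. At each vertex of the cycle that is not sharp, some edge
enters the disc. Hence $2n_1\geq rn_0+b$, and
\[
  n=m+(m-2)n_1-mn_0
  \geq m+\frac{m-2}{2}\,b+\Bigl(\frac{(m-2)r}{2}-m\Bigr)n_0
  \geq m+5b .
\]
In particular, $X$ has no cycle shorter than $m$. By Euler's formula, a
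planar graph with this property and with $k$ vertices has at most
$mk/(m-2)\leq4k/3$ edges.
\end{proof}

We need the following theorem of Tutte \cite{Tutte}.

\begin{theorem}[Tutte]\label{thm:tutte}
A locally finite graph has a perfect matching if and only if, for every
finite set $P$ of vertices, deleting $P$ leaves at most $|P|$ finite
components of odd order.
\end{theorem}

\begin{lemma}[Invariant matchings]\label{lem:matching}
Let $\Lambda\leq W$ be virtually abelian, and let $Y$ be a
$\Lambda$-invariant set of vertices of $X$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item every vertex of $Y$ has at least $r-1$ neighbors in $Y$;
\item every vertex of $Y$ has a stabilizer of order at most two in
$\Lambda$;
\item if a reflection in $\Lambda$ fixes both ends of an edge and one end
lies in $Y$, then so does the other.
\end{enumerate}
Then the subgraph induced on $Y$ has a $\Lambda$-invariant perfect
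matching.
\end{lemma}

\begin{proof}
In this proof, reflections and mirrors refer to the hyperbolic plane. The
group $\Lambda$ is discrete and elementary, and it has no parabolic
elements because $W$ is cocompact. By the classification of such groups
\cite[Section~5.1]{Beardon}, it is either finite and fixes a point, or
virtually cyclic and preserves a geodesic. In the first case, its mirrors
are concurrent. In the second, each mirror is the invariant geodesic or is
perpendicular to it. In both cases, the boundary of each component of the
complement of the mirrors lies in at most three mirrors.

We first match the vertices of $Y$ with nontrivial stabilizer. By (b), such
a vertex is fixed by exactly one reflection in $\Lambda$. Since $r$ is odd,
its mirror contains exactly one edge at that vertex. By (c) and (b), the
other end lies in $Y$ and has the same stabilizer. These edges form a
$\Lambda$-invariant matching.

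Let $Y'$ be the set of remaining vertices of $Y$, on which $\Lambda$ acts
freely. We claim that each $y\in Y'$ has at most three neighbors in
$Y\setminus Y'$. Let $z$ be such a neighbor. No mirror of $\Lambda$ meets
the open edge $yz$, since its reflection would fix $y$ or exchange $y$ and
$z$. Thus $z$ lies on one of the at most three mirrors bounding the
component of $y$. Two neighbors of $y$ on one mirror would form a $4$-cycle
with $y$ and its mirror image, contrary to \eqref{eq:cycles}. The claim
follows, and so each vertex of $Y'$ has at least $r-4\geq4$ neighbors in
$Y'$.

Let $\overline Y$ be the graph on the $\Lambda$-orbits in $Y'$ in which two
distinct orbits are adjacent if some edge of $X$ joins them. For finite
sets $P,Q$ of orbits, let $e(P,Q)$ be the number of $\Lambda$-orbits of
arcs from $\bigcup P$ to $\bigcup Q$. This quantity is symmetric in $P$ and
$Q$. As the action is free, it also counts the arcs from a set $R$ of
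representatives of $P$ to $\bigcup Q$. Let $\Phi$ run through a right
F\o lner sequence of $\Lambda$, with $\Phi=\Lambda$ if $\Lambda$ is finite.
The subgraph induced on $\Phi R$ has $|\Phi||P|$ vertices and
$(1-o(1))|\Phi|e(P,P)/2$ edges. Lemma~\ref{lem:cycles} therefore gives
\begin{equation}\label{eq:sparse}
  e(P,P)\leq\tfrac83|P| .
\end{equation}

Now let $Q$ be a union of finitely many finite components of
$\overline Y-P$. All neighbors in $Y'$ of vertices of $\bigcup Q$ lie in
$\bigcup(P\cup Q)$. By the degree bound and \eqref{eq:sparse},
\[
  8|Q|\leq2e(Q,Q)+2e(Q,P)
  \leq e(Q,Q)+e(P\cup Q,P\cup Q)
  \leq\tfrac83\bigl(2|Q|+|P|\bigr).
\]
Hence $|Q|\leq|P|$, and Theorem~\ref{thm:tutte} gives a perfect matching of
$\overline Y$. For each matched pair of orbits, take the $\Lambda$-orbit of
one edge joining them. By freeness, it covers each vertex of the two orbits
exactly once. This completes the matching.
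\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Put $\tau=\rho^2$, which also generates $\langle\rho\rangle$. The
isometries in Theorem~\ref{thm:main} are the elements of
\begin{equation}\label{eq:T}
  T=\bigl\{1,\ \tau,\ -\tau^2s_0,\ -\tau^3,\ -\tau^4,\ \tau^5s_0\bigr\}
  \cup\bigl\{\tau^js_2:6\leq j\leq r-1\bigr\}.
\end{equation}
In the order listed, they have the form $t_j=\tau^jh_j$, where $h_j\in H$
and $0\leq j<r$. They are distinct, since $H$ meets $\langle\tau\rangle$
trivially.

Let $\mathcal C$ be the countable family of great circles
$\Sph^2\cap(\gamma e_2)^\perp$, $\gamma\in\Gamma$. We split the sphere into
the $\Gamma$-invariant Borel sets
\[
  \Sph^2=\Omega_0\sqcup\Omega_1\sqcup\Omega_2
\]
of points lying on no circle, exactly one circle, and at least two circles
of $\mathcal C$, respectively.

\subsection{The majority rule}

\begin{proposition}\label{prop:generic}
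The set $\Omega_0$ has a $T$-tile $A_0$ that is the intersection of
$\Omega_0$ with a finite union of spherical polygons.
\end{proposition}

\begin{proof}
Let $\cN=\{w^je_2:0\leq j<m\}$. Since $s_0e_2=e_2$, this set is invariant
under $s_0$ and $s_1$, and $we_2=s_1e_2\ne e_2$. Thus $\cN$ is the vertex
set of a regular planar $m$-gon, in which $e_2$ and $s_1e_2$ are $(m-1)/2$
steps apart.

For $x\in\Omega_0$, none of the $m$ numbers $\langle x,n\rangle$,
$n\in\cN$, is zero. As $m$ is odd, one of the two signs is in the majority.
Put $p(x)=0$ if $\langle x,e_2\rangle$ has the majority sign, and $p(x)=1$
otherwise. The majority sign is the same for $x$, $s_0x$, and $s_1x$.
Therefore
\begin{equation}\label{eq:p-invariant}
  p(s_0x)=p(-x)=p(x),
\end{equation}
and $p(s_1x)=1$ exactly when $\langle x,s_1e_2\rangle$ has the minority
sign.

The vertices of the $m$-gon that give one sign are consecutive. If they
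include both $e_2$ and $s_1e_2$, there are at least $(m+1)/2$ of them.
Hence $p(x)$ and $p(s_1x)$ are not both equal to $1$, and
\begin{equation}\label{eq:lune-identity}
  p(x)+p(s_1x)=1_J(x),
  \qquad
  J=\{x:\langle x,e_2\rangle\langle x,s_1e_2\rangle<0\}.
\end{equation}
The vectors $e_2$ and $s_1e_2$ are orthogonal to $N$, and their inner
product is $1-2\beta^2=\cos(\pi/r)$. So $J$ consists of two opposite open
lunes of angle $\pi/r$ with vertices $\pm N$. In other words, $J$ is given
by an interval of length $\pi/r$ of longitudes modulo $\pi$. The rotation
$\rho$ through $\pi-\pi/r$ shifts longitudes modulo $\pi$ by $\pm\pi/r$.
Consequently, for each $x\in\Omega_0$, exactly one of the points
$\rho^jx$, $0\leq j<r$, lies in $J$.

Put $f(x)=p(x)+p(s_2x)$. Since
$s_1\langle\rho\rangle=s_2\langle\rho\rangle$, the identity
\eqref{eq:lune-identity} gives
\[
  \sum_{j=0}^{r-1}f(\rho^jx)
  =\sum_{j=0}^{r-1}\bigl(p(\rho^jx)+p(s_1\rho^jx)\bigr)=1 .
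\]
As $f$ takes nonnegative integer values, it is the indicator of a
$\langle\rho\rangle$-tile $A_0$ of $\Omega_0$. By \eqref{eq:p-invariant}
and the commutativity of $H$, this set is $H$-invariant. Thus
$t_jA_0=\tau^jA_0$, and $A_0$ is a $T$-tile. Finally, membership in $A_0$
depends only on the signs of finitely many linear forms.
\end{proof}

\subsection{Local patterns}

For the remaining points, we construct tiles of $\Gamma$ and apply
Lemma~\ref{lem:pullback}. Write $T=V\cup Us_0$, where
\[
  V=\{1,\tau,-\tau^3,-\tau^4\}\cup\{\tau^js_2:6\leq j\leq r-1\},
  \qquad U=\{-\tau^2,\tau^5\}.
\]
Both sets lie in $K$. A \emph{pattern} at the vertex $v(\gamma)$ is a pair
$(F,F')$ of subsets of $K\gamma$ such that the sets $gF$, $g\in V$, and
$gF'$, $g\in U$, together partition $K\gamma$. Some of these sets may be
empty.

Suppose that each vertex $y$ of $X$ carries a pattern $(F_y,F'_y)$. We call
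the patterns \emph{compatible} if
\begin{equation}\label{eq:compatible}
  F'_{v(s_0\delta)}\cap Ls_0\delta=s_0\bigl(F_{v(\delta)}\cap L\delta\bigr)
  \qquad\text{for every }\delta\in\Gamma .
\end{equation}
This is one condition for each arc. When it holds, the set
$A=\bigcup_yF_y$ satisfies $s_0A=\bigcup_yF'_y$. The translates $gA$,
$g\in V$, and $gs_0A$, $g\in U$, then partition every coset $K\gamma$.
Hence $A$ is a $T$-tile of $\Gamma$.

\begin{lemma}[Three patterns]\label{lem:patterns}
For every $\gamma\in\Gamma$, each of the following pairs is a pattern at
$v(\gamma)$:
\[
\begin{array}{lll}
  \text{the matched pattern:}& F=L\gamma, & F'=L\gamma;\\[2pt]
  \text{the sink:}& F=\emptyset, & F'=D\gamma;\\[2pt]
  \text{the relay:}& F=\{1,-\tau\}M\gamma,\quad
     & F'=\{\tau^{-2},\tau^{-3}\}M\gamma .
\end{array}
\]
We call $\gamma$ a base of the pattern. Each pattern depends only on
$M\gamma$.
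\end{lemma}

\begin{proof}
We may take $\gamma=1$. The matched pattern is valid because $V\cup U$
contains one element of each coset $\tau^jL$. The sink is valid because
$-\tau^2D=-D$ and $\tau^5D=D$.

For the relay, note that the $2r$ elements $\pm\tau^j$ represent the cosets
in $K/M$, and that $s_2\tau M=\tau^{-1}M$. Each translate consists of two
cosets, with the following representatives:
\[
\begin{array}{c|ccccc}
  \text{translate}&F&\tau F&-\tau^3F&-\tau^4F&\tau^js_2F\ \ (6\leq j\leq r-1)\\
  \hline
  \text{cosets}&1,\,-\tau&\tau,\,-\tau^2&-\tau^3,\,\tau^4&-\tau^4,\,\tau^5
  &\tau^j,\,-\tau^{j-1}
\end{array}
\]
These cosets are distinct, and the four that are missing are represented by
$-1$, $-\tau^{-1}$, $\tau^3$, and $\tau^2$. The first two form $-\tau^2F'$,
and the last two form $\tau^5F'$.
\end{proof}

A perfect matching of $X$ gives compatible patterns. Namely, at each vertex
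we use the matched pattern with base $\gamma$, where $a(\gamma)$ is the arc
from that vertex to its partner.

\begin{proposition}\label{prop:nonpolar}
Let $\xi$ be a line that is not polar. Then the orbit of lines $\Gamma\xi$
has a $T$-tile.
\end{proposition}

\begin{proof}
The stabilizer of $\xi$ in $\Gamma$ is $\pm\Lambda$, where $\Lambda$ is its
stabilizer in $W$. By Lemma~\ref{lem:stabilizers}(ii), we can apply
Lemma~\ref{lem:matching} with $Y$ the set of all vertices. The resulting
matching gives a $T$-tile of $\Gamma$ that is invariant under right
multiplication by $\pm\Lambda$. Lemma~\ref{lem:pullback} completes the
proof.
\end{proof}

\subsection{The orbit of the poles}

Let $(F,F')$ be a sink or a relay, and let $a(\delta)$ be an arc leaving
its vertex. We call this arc an \emph{exit} if $F\cap L\delta$ is nonempty,
and an \emph{entrance} if $F'\cap L\delta$ is nonempty. Exits and entrances
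are called \emph{ports}, and the nonempty intersection is the \emph{label}
of the port.

At a sink, all $r$ arcs are entrances, and each label is a coset $M\delta$.
At a relay with base $\gamma$, the identity $\tau^js_2=s_2\tau^{-j}$ shows
that there are exactly seven ports:
\begin{itemize}
\item the exit $a(\gamma)$, with label $M\gamma$;
\item the exits $a(\tau^{\pm1}\gamma)$, each labeled by a single element;
\item the entrances $a(\tau^{\pm2}\gamma)$ and $a(\tau^{\pm3}\gamma)$, each
labeled by a single element.
\end{itemize}
No arc is both an exit and an entrance. In the cyclic order
\eqref{eq:cyclic}, these ports have positions $0,\pm2,\pm4,\pm6$, and the
arcs next to the exits have positions $\pm1,\pm3$. A number from the first
list and a number from the second differ by an odd integer of absolute
value at most $9<r$. Therefore
\begin{equation}\label{eq:isolated}
  \text{an exit is never consecutive with another port at the same vertex.}
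\end{equation}

\begin{proposition}\label{prop:polar}
The orbit $\Gamma N$ has a $T$-tile.
\end{proposition}

\begin{proof}
We first define a rooted tree $\cT$ whose nodes carry sinks and relays. The
root carries the sink with base $1$. Each port of a node, other than the
one leading back to its parent, has one child, whose pattern is given by
the following rule.
\begin{center}
\begin{tabular}{lll}
\toprule
Port of the parent & Label & Pattern of the child\\
\midrule
exit & $M\delta$ & sink with base $s_0\delta$\\
entrance & $M\delta$ & relay with base $s_0\delta$\\
exit & $\{\delta\}$ & relay with base $\tau^2s_0\delta$\\
entrance & $\{\delta\}$ & relay with base $-\tau^{-1}s_0\delta$\\
\bottomrule
\end{tabular}
\end{center}
Since $s_0$ commutes with $M$, the first two rows do not depend on the
representative $\delta$. In each row, the child is a pattern at
$v(s_0\delta)$, the far end of $a(\delta)$. The formulas in
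Lemma~\ref{lem:patterns} show that the reverse arc $a(s_0\delta)$ is a port
of the child of the opposite kind, and that its label is $s_0$ times the
label of the parent's port. Thus \eqref{eq:compatible} holds in both
directions along every edge of $\cT$. Sending each node to its vertex
defines a locally injective graph map $\cT\to X$.

We claim that this map is injective, and that every vertex outside its
image has at most one neighbor in the image. If the map is not injective,
take a shortest path in $\cT$ between two distinct nodes with the same
image. Its image is a simple cycle. If the map is injective and an outside
vertex has two neighbors in the image, then that vertex and the tree path
between the two neighbors form a simple cycle. In either case we have a
simple cycle, of length $n$ say, in which at least $n-3$ consecutive
vertices are images of interior nodes of a path in $\cT$. Every edge of
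$\cT$ is an exit at one of its ends. By \eqref{eq:isolated}, of any two
adjacent interior nodes, at least one gives a vertex that is not sharp.
Hence $b\geq(n-4)/2$, which contradicts \eqref{eq:cycles}. This proves the
claim, and we now regard $\cT$ as a subtree of $X$.

Right multiplication by an element of $D$ preserves the pattern at the root
and commutes with the rule in the table. Therefore $\cT$, together with its
patterns, is $D$-invariant. Let $Y$ be the set of vertices outside $\cT$.
We check the hypotheses of Lemma~\ref{lem:matching} for $\Lambda=D$.
Condition (a) follows from the claim. Condition (b) holds because a
nontrivial rotation in $D$ fixes no vertex other than $v_0$. For (c), let
$s\in D$ be a reflection. At each vertex that it fixes, $s$ fixes exactly
one neighbor. Let $u$ be the fixed neighbor of $v_0$; the edge $v_0u$
belongs to $\cT$, because the root is a sink. The nodes of $\cT$ fixed by
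$s$ form a subtree, which must then be the single edge $v_0u$. So $v_0u$ is
the only edge of $X$ that is fixed pointwise by $s$ and has an end in
$\cT$. This gives (c).

Lemma~\ref{lem:matching} now provides a $D$-invariant perfect matching of
$Y$. Give the vertices of $Y$ the corresponding matched patterns. Condition
\eqref{eq:compatible} holds on the edges of $\cT$ and on the edges of the
matching. On all other edges, both of its sides are empty. We obtain a
$T$-tile of $\Gamma$ that is invariant under right multiplication by $D$.
By Lemmas~\ref{lem:stabilizers}(i) and~\ref{lem:pullback}, it projects to a
$T$-tile of $\Gamma N$.
\end{proof}

\subsection{Assembling the pieces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\Omega_0$, we use the tile $A_0$ from Proposition~\ref{prop:generic}.

For $x\in\Omega_1$, let $\phi(x)$ be the line normal to the unique circle
of $\mathcal C$ through $x$. This is an equivariant Borel map onto the
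countable orbit of $\R e_2$. By Lemma~\ref{lem:stabilizers}(iii) and
Proposition~\ref{prop:nonpolar}, that orbit has a $T$-tile. Its preimage
$A_1$ is a Borel $T$-tile of $\Omega_1$.

The set $\Omega_2$ is countable. It contains $\Gamma N$, which has a
$T$-tile by Proposition~\ref{prop:polar}. If
$x\in\Omega_2\setminus\Gamma N$, then $\R x$ is not polar, since
$-1\in\Gamma$. We pull back a tile from Proposition~\ref{prop:nonpolar}
along the map $y\mapsto\R y$ to get a $T$-tile of $\Gamma x$. Taking one
tile in each orbit gives a countable $T$-tile $A_2$ of $\Omega_2$. Thus
\[
  A=A_0\cup A_1\cup A_2
\]
is a Borel $T$-tile of $\Sph^2$, and it agrees with a finite union of
polygons off the circles of $\mathcal C$.

It remains to see that no choice is needed. Listing the words in
$s_0,s_1,s_2,-1$ enumerates $\Gamma$. This in turn enumerates the vertices
and edges of $X$, the circles of $\mathcal C$, and the points of
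$\Omega_2$. From each orbit in $\Omega_2$ we take the first point.
Theorem~\ref{thm:tutte} is applied only to enumerated graphs, for which its
compactness argument needs no choice. Whenever Lemma~\ref{lem:matching} is
used, the invariant perfect matchings form a nonempty closed subset of
$\{0,1\}^{\mathbb N}$, and we take its lexicographically least element.
These conventions determine $A$.
\end{proof}

The proof of Theorem~\ref{thm:higher} follows the usual way of lifting a
division to a higher dimension, as in \cite[Theorem~6.6]{TW} and
\cite{CGP}. We use one of the new coordinates to correct the determinant.

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Write $\R^{d+1}=\R^3\times\C^q$, where $q=(d-2)/2\geq1$. Put
$\omega=e^{2\pi i/r}$ and
\[
  B=\{z\in\C\setminus\{0\}:|\arg z|<\pi/r\ \text{ or }\ \arg z=\pi\}.
\]
The set $B$ is invariant under complex conjugation. Since $r$ is odd, the
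angles $\pi+2\pi j/r$ run through all odd multiples of $\pi/r$. Hence the
sets $\omega^jB$, $0\leq j<r$, partition $\C\setminus\{0\}$.

Let $A$ and $t_j$ be as in Theorem~\ref{thm:main}. Let $\kappa_j$ be the
identity of $\C$ if $\det t_j=1$, and complex conjugation otherwise. Then
\[
  \tilde t_j(x,z_1,\dots,z_q)
  =\bigl(t_jx,\ \omega^j\kappa_j(z_1),\ \omega^jz_2,\ \dots,\ \omega^jz_q\bigr)
\]
belongs to $\SO(d+1)$. Let $\tilde A$ consist of $A\times\{0\}$ and of all
$(x,z)\in\Sph^d$ such that $z\ne0$ and the first nonzero coordinate of $z$
lies in $B$. This set is Borel. Its images under the $\tilde t_j$ partition
the set $\{z\ne0\}$ by the properties of $B$, and they partition the
subsphere $\{z=0\}$ by Theorem~\ref{thm:main}.
\end{proof}

\section{Open questions}\label{sec:open-questions}

The factors $-1$ and $s_2$ in \eqref{eq:T} are what make the relay
possible, and they bring in isometries of both orientations.

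\begin{question}
Does $\Sph^2$ have a Borel $r$-division by rotations for every sufficiently
large prime $r$?
\end{question}

The proof of Proposition~\ref{prop:generic} works for every odd $r\geq3$.
Our treatment of the poles, on the other hand, needs seven ports and the
separation property \eqref{eq:isolated}.

\begin{question}
Does $\Sph^2$ have a Borel $r$-division for $r=3$, $5$, or $7$?
\end{question}

\end{document}
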